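\documentclass[leqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\BC}{\mathbb C}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\CT}{\mathcal T}
\newcommand{\CW}{\mathcal W}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\lam}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\vmo}{\mathrm{vmo}^{-1}}
\allowdisplaybreaks

\begin{document}
\title[The Immersed Boundary Problem with Critical Flows]{The Immersed Boundary Problem in 2-D:\\ Critical Initial Flows}
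\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a closed elastic string moving in a Navier-Stokes fluid that fills the plane. Tong and Wei proved local well-posedness for well-stretched $C^1$ strings and initial flows $u_0\in L^p$, $2<p<\infty$. We treat scaling-critical flows. For $u_0\in\vmo$ and a well-stretched Lipschitz string, we give a necessary and sufficient condition for the existence of a regular mild solution. The condition involves only the passive transport of the string by the unforced flow. The solution is unique, and the string becomes real-analytic instantly. At the endpoint $p=2$, for $C^1$ strings, the answer is as follows. The problem is solvable for every $u_0\in L^{2,1}$. For every $u_0\in L^2$, it is solvable for all translates of the string outside a set of Hausdorff dimension at most one. However, there are arbitrarily small flows in $\bigcap_{q>1}L^{2,q}$ for which no uniformly well-stretched mild solution exists, and for a fixed string such non-existence is Baire-generic in $L^2$.
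\end{abstract}
\maketitle

\section{Introduction}

The immersed boundary problem of Peskin \cite{Pe} couples an elastic structure to a viscous incompressible fluid. The structure exerts a singular force on the fluid and is carried along by it. This paper concerns a closed string in the plane, at positive Reynolds number. Our goal is to determine which initial flows of critical regularity, in particular which flows of finite energy, give rise to a solution.

\subsection{Problem formulation}
Let $X=X(s,t)$ be the position of the material point $s\in\T=\R/2\pi\mathbb Z$, and let $u$ and $P$ be the velocity and the pressure. For a Hookean string, the dimensionless system is
\begin{equation}\label{IB}
\begin{gathered}
Re\,(\pa_tu+u\cdot\na u)+\na P=\Delta u+\int_\T X_{ss}(s,t)\,\delta(x-X(s,t))\,ds,\qquad \operatorname{div}u=0,\\
\pa_tX(s,t)=u(X(s,t),t),\qquad (u,X)|_{t=0}=(u_0,X_0).
\end{gathered}
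\end{equation}
Multiplying $x$, $X$ and $u$ by $Re^{1/2}$, with $t$ unchanged, turns $Re$ into $1$. We do not normalize the size of the string, so we may and do assume $Re=1$.

\subsection{Related studies}
The Stokes case $Re=0$ was first analyzed by Lin and Tong \cite{LT} and by Mori, Rodenberg and Spirn \cite{MRS}. Critical classes of strings were treated in \cite{CS,CHN,CN,GH,GMS}. Among these, \cite{GH} allows small corners, and \cite{GMS} proves analytic smoothing for strings near a circle. See \cite{GHKMZ} for a recent critical theory in 3-D.

For $Re>0$, the only well-posedness result for \eqref{IB} that we know is due to Tong and Wei \cite{TW}. They construct a unique mild solution when $X_0\in C^1$ is well-stretched and $u_0\in L^p$ with $2<p<\infty$. They note that this is critical for $X_0$ but only almost critical for $u_0$ \cite[Remark 2.1]{TW}. They also prove that $X(t)\in C^{2,\beta}$ for $t>0$ and $\beta<1$, and explain why their framework seems to stop at $C^{2,1}$ \cite[Remark 2.2]{TW}. We remove both restrictions.

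Without the string, the Navier-Stokes equation is locally well-posed in $\vmo$, by Koch and Tataru \cite{KT}. For $L^2$ data, the flow map is H\"older continuous of every order less than one, by Chemin and Lerner \cite{CL}, but one does not expect it to be Lipschitz. The same difficulty arises for density patches. There, Lipschitz boundaries persist for $u_0\in\dot B^0_{2,1}$ \cite{SV}, while for $u_0\in L^2$ one has well-posedness and H\"older control of the boundary \cite{V}. In \eqref{IB} the force depends on two derivatives of the transported curve, so the distortion of the curve affects solvability itself.

Several ingredients of our proofs are borrowed. The splitting of the string velocity into a steady Stokes part and a memory term, and the quadratic bound on the Stokes remainder, follow \cite{TW}, which builds on \cite{LT,MRS}. We reprove them because we need complex-valued strings. The proof of analyticity uses Angenent's parameter trick \cite{A}, which Pr\"uss and Simonett \cite{PS} applied to two-phase flows with surface tension. Deducing contraction from holomorphy is the idea behind the Earle-Hamilton theorem \cite{EH}. Our extension operator is a continuous version of Shepard's interpolation \cite{Sh}. The counterexample uses a hyperbolic point with borderline strain, as in Bahouri and Chemin \cite{BC}.

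\subsection{Organization of the paper}
Section \ref{s2} fixes the notation and states the results. Section \ref{s3} contains the estimates for the flow and for the string velocity. Solutions are constructed in Section \ref{s4}. Section \ref{s5} proves the necessity of the criterion, uniqueness, and analyticity. Section \ref{s6} verifies the criterion for explicit classes of data and treats $u_0\in L^2$. Auxiliary estimates are proved in the two appendices.

\section{Preliminaries and Main Results}\label{s2}

\subsection{Definitions and notations}
We write $X'=\pa_sX$ and $\Lambda=(-\pa_s^2)^{1/2}$. The spatial $L^p$ norm is $\|\cdot\|_p$, and the spatial $\dot C^\gamma$ seminorm is $[\cdot]_\gamma$. For $|h|\le\pi$, let
\[
\delta_hf(s)=f(s+h)-f(s),\qquad \delta_h^2f=\delta_hf+\delta_{-h}f .
\]
We abbreviate $v(X(s,t),t)$ as $v\circ X$. Initial velocities are always divergence-free.

\begin{itemize}
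\item A curve $A:\T\to\R^2$ is \emph{$(\lam,M)$-stretched} if $\lam|h|\le|\delta_hA(s)|\le M|h|$ for all $s$ and $|h|\le\pi$. It is \emph{well-stretched} if this holds for some $0<\lam\le M$.

\item A \emph{string history} on $[0,T]$ with constants $(\lam,M)$ is a real-valued $X\in C(\T\times[0,T])$ such that every $X(t)$ is $(\lam,M)$-stretched and $\sup_{0<t\le T}t^{1/2}[X'(t)]_{1/2}<\infty$. By interpolation, $X'$ is then continuous for $t>0$.

\item Roughness at the initial time is measured by
\[
\kappa(X)=\limsup_{t\to0^+}t^{1/2}[X'(t)]_{1/2},\qquad
\omega(X)=\limsup_{t\to0^+}\ \frac1t\sup_{|h|\le t}\|\delta_h^2X(t)\|_\infty .
\]
The second definition also applies to a fixed curve $X_0$. If $X_0\in C^1$, then $\omega(X_0)=0$. If $X_0$ is piecewise $C^1$, then $\omega(X_0)$ is the largest jump of $X_0'$.

\item $E_T$ is the space of continuous vector fields on $\R^2\times(0,T]$ with finite norm
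\[
\|u\|_{E_T}=\sup_{0<t\le T}t^{1/2}\|u(t)\|_\infty+\sup_{x,\;0<t\le T}\Big(\frac1t\int_0^t\!\!\int_{|y-x|<\sqrt t}|u|^2\,dy\,d\tau\Big)^{1/2}.
\]
The subspace $E^0_T$ consists of those $u$ with $\|u\|_{E_t}\to0$ as $t\to0$. We write $u_0\in\vmo$ if $e^{t\Delta}u_0\in E_1^0$. This class contains $L^p$ for $2\le p\le\infty$. For $p=2$ this follows from $\|e^{t\Delta}u_0\|_{E_T}\le C\|u_0\|_2$ and density.

\item For $T\le1$, $\CF_T$ is the Banach space of continuous $f:\T\times(0,T]\to\BC^2$ with finite norm
\[
\|f\|_{\CF}=\sup_{0<t\le T}\big(t^{1/4}\|f(t)\|_\infty+t^{1/2}[f(t)]_{1/2}\big).
\]
$\CW_T$ is the Banach space of $\BC^2$-valued $W\in C(\T\times[0,T])\cap C^1(\T\times(0,T])$ with $W(0)=0$ and finite norm
\[
\|W\|_\CW=\|\pa_tW\|_\CF+\sup_{0<t\le T}t^{1/2}[W'(t)]_{1/2}.
\]
\end{itemize}
For $0<h\le\pi$ we have
\begin{equation}\label{diffq}
\|f'-h^{-1}\delta_hf\|_\infty\le h^{1/2}[f']_{1/2}.
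\end{equation}
Integrating $\pa_tW$ in time and using \eqref{diffq} with $h=t$, we get
\begin{equation}\label{Wb}
\|W(t)\|_\infty\le\tfrac43t^{3/4}\|W\|_\CW,\qquad [W(t)]_{1/2}\le2t^{1/2}\|W\|_\CW,\qquad\|W'(t)\|_\infty\le3\|W\|_\CW .
\end{equation}
Unless stated otherwise, constants $C$ and $c$ depend only on $\lam$ and $M$.

\subsection{Basic quantities and decomposition of the flow field}
Let $\Gamma_\theta$ be the heat kernel and $\mathbb P$ the Leray projection. The kernel of $e^{\theta\Delta}\mathbb P$ is
\begin{equation}\label{Kdef}
K_{ij}(x,\theta)=\delta_{ij}\Gamma_\theta(x)+\int_\theta^\infty\pa_i\pa_j\Gamma_{\theta'}(x)\,d\theta'.
\end{equation}
Define $\big(\CK_\theta(x)(a\otimes b)\big)_i=\sum_{j,k}\pa_kK_{ij}(x,\theta)a_kb_j$. The response of the linearized fluid to the string, and the convection term, are
\begin{align*}
S[X](x,t)&=\int_0^t\!\int_\T\CK_{t-\tau}(x-X(s,\tau))(X'\otimes X')(s,\tau)\,ds\,d\tau,\\
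B(u,\tilde u)(x,t)&=-\int_0^t\!\int_{\R^2}\CK_{t-\tau}(x-y)(u\otimes\tilde u)(y,\tau)\,dy\,d\tau .
\end{align*}
In $S[X]$ the $s$-integral is taken first. This is the field called $u_X^\nu$ in \cite{TW}.

We use the bilinear estimate of Koch and Tataru \cite{KT}: with $C$ independent of $T$,
\begin{equation}\label{KT}
\|B(u,\tilde u)\|_{E_T}\le C\|u\|_{E_T}\|\tilde u\|_{E_T}.
\end{equation}
For $u_0\in\vmo$ and small $T$, it yields a unique $v\in E^0_T$ with
\[
v=e^{t\Delta}u_0+B(v,v).
\]
We call $v$ the \emph{free flow}. By Lemma \ref{Lv} below, it has a unique flow map $\Phi_t$ with $\Phi_0=\mathrm{id}$. The \emph{passive string} is
\[
Z(s,t)=\Phi_t(X_0(s)).
\]
Neither $v$ nor $Z$ involves elasticity.

We shall decompose $u=v+S[X]+R$, where $R$ is subcritical. The results below reflect two time scales. A piece of string of length $h$ sees the free flow as an almost linear field once $t\gg h^2$. Elasticity acts on that piece only when $t\gtrsim h$. In between, the piece is strained passively, and for critical data this strain need not be small.

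\subsection{Statement of the main results}

\begin{definition}\label{def}
Let $u_0\in\vmo$ and let $X_0$ be well-stretched. A \emph{mild solution} of \eqref{IB} on $[0,T]$ consists of $u\in E_T^0$ and a string history $X$ such that
\begin{align}
u&=e^{t\Delta}u_0+S[X]+B(u,u),\label{fluid}\\
X(s,t)&=X_0(s)+\int_0^tu(X(s,\tau),\tau)\,d\tau.\label{kin}
\end{align}
It is \emph{regular} if $\kappa(X)=0$.
\end{definition}

Every mild solution with $X\in C([0,T];C^1)$ is regular; see Lemma \ref{LC1}. The solutions of \cite{TW} are regular mild solutions, by \cite[Theorem 2.2]{TW}.

Our criterion consists of two conditions on the passive string:
\begin{itemize}
\item[(K1)] There are $\lam,M,T>0$ such that $\lam|h|\le|\delta_hZ(s,t)|\le M|h|$ for all $s$, whenever $0<t\le T$ and $t\le|h|\le\pi$.
\item[(K2)] $\omega(Z)=0$.
\end{itemize}

\begin{thm}[Solvability criterion]\label{T1}
Let $u_0\in\vmo$ and let $X_0$ be well-stretched. A regular mild solution exists on some time interval if and only if \textup{(K1)} and \textup{(K2)} hold. It is then unique, extends to a unique maximal solution, and satisfies
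\begin{equation}\label{layer}
\lim_{t\to0^+}\|X'(t)-t^{-1}\delta_tZ(t)\|_\infty=0 .
\end{equation}
More precisely, for all $0<\lam\le M$ there are $\kappa_*(\lam,M)>0$ and $\omega_*(\lam,M)>0$ with the following properties.
\begin{enumerate}
\item If there is a mild solution with constants $(\lam,M)$, regular or not, then \textup{(K1)} holds with constants $(\lam/2,2M)$, and $\omega(Z)\le C\kappa(X)$.
\item If \textup{(K1)} holds with constants $(\lam,M)$ and $\omega(Z)\le\omega_*(\lam,M)$, then there is a mild solution with constants $(\lam/4,4M)$ and $\kappa(X)\le C\omega(Z)^{1/2}\le\kappa_*(\lam/4,4M)$.
\item Two mild solutions coincide if both are $(\lam,M)$-stretched for small $t$ and satisfy $\kappa(X)\le\kappa_*(\lam,M)$.
\end{enumerate}
\end{thm}

\begin{thm}[Analyticity of the string]\label{T2}
For every mild solution on $[0,T]$, the curve $X(\cdot,t)$ is real-analytic for each $t\in(0,T]$. If the solution has constants $(\lam,M)$ and $\kappa(X)\le c$, then for all small $t$ and all $k\ge0$,
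\begin{equation}\label{anal}
\|\pa_s^{k+1}X(t)\|_\infty\le2M\,k!\,(ct)^{-k}.
\end{equation}
\end{thm}

To verify the criterion, we introduce the strain accumulated between the two time scales:
\[
\CA=\limsup_{h\to0^+}\ \sup_{s\in\T}\int_{h^2}^h|\na v(Z(s,t),t)|\,dt .
\]

\begin{thm}[Sufficient conditions]\label{T3}
Let $u_0\in\vmo$, let $X_0$ be $(\lam,M)$-stretched, and suppose $\CA<\infty$.
\begin{enumerate}
\item A mild solution exists if $\omega(X_0)\le c(\lam,M,\CA)$. In particular, small corners are allowed. The solution is regular if $\omega(X_0)=0$.
\item If $X_0\in C^1$ and $\CA=0$, then $X\in C([0,T];C^1)$.
\end{enumerate}
Moreover, $\CA=0$ whenever $\|e^{t\Delta}u_0\|_\infty=O(t^{-\sigma})$ as $t\to0$ for some $\sigma<\frac12$.
\end{thm}

The last statement covers $L^p$ for $2<p\le\infty$. Thus Theorems \ref{T1} and \ref{T3} contain the existence and uniqueness statement of \cite[Theorem 2.1]{TW}, and Theorem \ref{T2} applies to the solutions constructed there.

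We now turn to the endpoint $p=2$. Below, $L^{2,q}$ denotes the Lorentz space, and $u_0^*$ the decreasing rearrangement of $|u_0|$.

\begin{thm}[Flows of finite energy]\label{T4}
Let $X_0\in C^1$ be well-stretched.
\begin{enumerate}
\item For $u_0\in L^2$,
\[
\CA=\limsup_{h\to0^+}\ \sup_{s\in\T}\int_{h^2}^h|\na e^{t\Delta}u_0(X_0(s))|\,dt .
\]
In particular, a unique mild solution with $X\in C([0,T];C^1)$ exists if $\int_0^1\|\na e^{t\Delta}u_0\|_\infty dt<\infty$, and this holds for all $u_0\in L^{2,1}$. A unique regular solution exists if $u_0^*(r)=O\big(r^{-1/2}/\ln(1/r)\big)$ as $r\to0$.

\item For every $u_0\in L^2$ there is a set $\mathcal S\subset\R^2$ of Hausdorff dimension at most $1$ such that, for all $a\notin\mathcal S$, the data $(u_0,X_0+a)$ admit a unique mild solution with $X\in C([0,T];C^1)$ for some $T>0$.

\item There is a compactly supported, divergence-free $u_\star\in\bigcap_{q>1}L^{2,q}$, smooth away from $0$, with
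\[
|u_\star(x)|\le\frac{C\ln\ln(1/|x|)}{|x|\ln(1/|x|)}\quad\text{near }0,
\]
which has the following property. For all $b>0$, $s_0\in\T$ and divergence-free $\tilde u\in L^{2,1}$, the initial flow $u_0=\tilde u+b\,u_\star(\cdot-X_0(s_0))$ admits no mild solution on any time interval.

\item The set of divergence-free $u_0\in L^2$ that admit a mild solution is meagre in the space of divergence-free $L^2$ fields.
\end{enumerate}
\end{thm}

\begin{rmk}
Part (3) shows that the exponent $1$ in $L^{2,1}$ is optimal, and that the logarithmic condition in (1) is optimal up to a double logarithm. It also shows that the dimension in (2) is optimal: for $u_0=u_\star$, every $a\in-X_0(\T)$ is exceptional. Non-existence occurs even when $X_0$ is an equilibrium circle and the kinetic energy is arbitrarily small. It persists if the velocity is sought in the energy class; see Remark \ref{R4}.
\end{rmk}

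\begin{rmk}
Non-existence refers to Definition \ref{def}, which requires the string to be uniformly well-stretched, as in \cite{TW}. We do not exclude weaker solutions whose stretching degenerates as $t\to0$. We also leave open whether non-regular solutions exist when (K1) holds but $\omega(Z)$ is large.
\end{rmk}

\section{Estimates for the Basic Quantities}\label{s3}

\subsection{Summary of the estimates}
The first two lemmas concern the free flow. Set $\eta(T)=C_0\|v\|_{E_T}$, where $C_0$ is a large universal constant. Then $\eta(T)\to0$ as $T\to0$. Throughout this section, $T\le1$ and $\eta=\eta(T)$ is below a small universal constant, which we take to be at most $\frac18$.

\begin{lem}\label{Lv}
For $0<t\le T$, the field $v(t)$ extends holomorphically to a neighborhood of $\Omega_t=\{z\in\BC^2:|\operatorname{Im}z|\le\sqrt t/2\}$. The extension is continuous in $(z,t)$, and on $\Omega_t$
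\begin{equation}\label{vb}
|\na^kv(z,t)|\le Ct^{-k/2}\|v(t/2)\|_\infty\le\eta\,t^{-(1+k)/2},\qquad k=0,1,2.
\end{equation}
There is a unique flow map $\Phi_t$ with $\Phi_0=\mathrm{id}$, and it is continuous in $(x,t)$. For $0<\tau\le t\le T$,
\begin{equation}\label{flow}
|\Phi_t(x)-x|\le2\eta\sqrt t,\qquad (\tau/t)^\eta\le\frac{|\Phi_t(x)-\Phi_t(y)|}{|\Phi_\tau(x)-\Phi_\tau(y)|}\le(t/\tau)^\eta .
\end{equation}
\end{lem}

\begin{lem}\label{Ltrack}
\begin{enumerate}
\item Let $A:\T\to\R^2$ be $M$-Lipschitz and let $D:\T\to\Omega_t$. Then $F=v(A+D,t)-v(A,t)$ satisfies
\begin{equation}\label{comp}
|F|\le\frac\eta t|D|,\qquad|\delta_hF|\le\frac\eta t|\delta_hD|+\frac{2\eta}{t^{5/4}}(M|h|)^{1/2}\|D\|_\infty .
\end{equation}
\item Let $X_1,X_2\in C(\T\times[0,T])$ be real-valued, with $X_1(0)=X_2(0)$ and $f_i:=\pa_tX_i-v\circ X_i\in\CF_T$. If every $X_1(t)$ is $M$-Lipschitz, then
\[
\|\pa_t(X_2-X_1)\|_\CF\le C\|f_2-f_1\|_\CF.
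\]
\end{enumerate}
\end{lem}

No Lipschitz bound on $X_2$ is needed in (2), so we may take $X_2=Z$.

The field $S[X]$ has limited smoothness across the string, so it does not depend smoothly on $X$ at fixed Eulerian points. We therefore pull the fluid back to a reference history $Y$. Consider maps $\Psi:\R^2\times[0,T]\to\BC^2$ with $\Psi(y,0)=y$ and
\begin{equation}\label{Psi}
|\Psi(y,t)-\Psi(y',\tau)-(y-y')|\le\tfrac14\big(|y-y'|+|t-\tau|^{1/2}\big).
\end{equation}
Put $X=\Psi\circ Y$ and $V=v\circ\Psi$. The latter is defined because $|\Psi(y,t)-y|\le\sqrt t/4$. Set
\begin{align*}
S^\Psi(y,t)&=\int_0^t\!\int_\T\CK_{t-\tau}(\Psi(y,t)-X(s,\tau))(X'\otimes X')(s,\tau)\,ds\,d\tau,\\
B^\Psi(U_1,U_2)(y,t)&=-\int_0^t\!\int_{\R^2}\CK_{t-\tau}(\Psi(y,t)-\Psi(y',\tau))\big((U_1\otimes U_2)\det\na\Psi\big)(y',\tau)\,dy'\,d\tau .
\end{align*}

\begin{lem}\label{Lfluid}
Let $Y$ be a string history with constants $(\lam,M)$, and let $\Psi$ be as above. Assume $\|X'(t)\|_\infty\le2M$ and $t^{1/2}[X'(t)]_{1/2}\le N$.
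\begin{enumerate}
\item We have $\|S^\Psi(t)\|_\infty\le CN^{1/2}t^{-1/8}$ and $[S^\Psi(t)]_{1/2}\le CNt^{-1/2}$.
\item If $\eta+T\le c(\lam,M,N)$, the Picard iterates for
\begin{equation}\label{Ueq}
U=S^\Psi+B^\Psi(V,U)+B^\Psi(U,V)+B^\Psi(U,U),
\end{equation}
started from $0$, converge in the norm $\sup_tt^{1/8}\|U(t)\|_\infty$. The limit $U=S^\Psi+R$ is continuous for $t>0$, and
\[
t^{1/8}\|R(t)\|_\infty+t^{3/8}[R(t)]_{1/2}\le C(\lam,M,N).
\]
\item If $\Psi$ is real, then $u[X]:=v+U\circ\Psi^{-1}$ is the only solution of \eqref{fluid} in $E_T^0$.
\end{enumerate}
\end{lem}

The next lemma provides such maps $\Psi$.

\begin{lem}\label{Lext}
Let $Y$ be a string history with constants $(\lam,M)$. Assume that $Y$ is $C^1$ for $t>0$ and $\|\pa_tY\|_\infty\le t^{-1/2}$. There is a linear operator $\CE$ on $\CW_T$, preserving real functions, such that $(\CE W)(Y(s,t),t)=W(s,t)$, $(\CE W)(\cdot,0)=0$, and
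\[
|\CE W(y,t)-\CE W(y',\tau)|\le C\|W\|_\CW\big(|y-y'|+|t-\tau|^{1/2}\big).
\]
\end{lem}

Finally, we identify the principal part of the velocity on the string. Note that $S^\Psi\circ Y$ depends only on $X$. We denote it by
\[
S_X(s,t)=\int_0^t\!\int_\T\CK_{t-\tau}(X(s,t)-X(s',\tau))(X'\otimes X')(s',\tau)\,ds'\,d\tau .
\]

\begin{lem}\label{Lstring}
Let $Y$ be a string history with constants $(\lam,M)$, and let $X$ be $\BC^2$-valued and $C^1$ for $t>0$. Assume that for $0<t\le T$ and $|h|\le t$,
\[
\|X'-Y'\|_\infty\le\frac\lam4,\qquad t^{1/2}[X']_{1/2}\le N,\qquad\|\pa_tX\|_\infty\le\frac1{8\sqrt t},\qquad\|\delta_h\pa_tX\|_\infty\le N\Big(\frac{|h|}t\Big)^{1/2}.
\]
Then $S_X=-\frac14\Lambda X+g_X+H_X$, where, with $C_N=C(\lam,M,N)$,
\[
\|g_X\|_\infty+\|H_X\|_\infty\le C_Nt^{-1/8},\qquad[H_X]_{1/2}\le C_Nt^{-1/4},\qquad[g_X]_{1/2}\le C\big(1+[X']_{1/4}^2\big).
\]
\end{lem}

\subsection{Estimates for the free flow}

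\begin{proof}[Proof of Lemma \ref{Lv}]
Analyticity of mild solutions is well known \cite{GK,MS}. We recall the argument in the form needed here.

Take $t/2$ as the initial time, and let $\tau\in(0,t/2]$ be the elapsed time. Consider bounded continuous fields $f(z,\tau)$ that are holomorphic for $|\operatorname{Im}z|<\sqrt\tau$, with the supremum norm. The field $e^{\tau\Delta}v(t/2)$ has norm at most $e^{1/4}\|v(t/2)\|_\infty$.

To evaluate $B$ at $(z,\tau)$, shift the spatial integration at time $\tau'<\tau$ to the plane $\operatorname{Im}z'=\sqrt{\tau'/\tau}\operatorname{Im}z$. Then $|\operatorname{Im}(z-z')|\le\sqrt{\tau-\tau'}$. By Lemma \ref{Lker}, $B$ has norm at most $C\sqrt t$ on this space. Since $\sqrt t\,\|v(t/2)\|_\infty$ is small, Picard iteration gives a solution of norm at most $C\|v(t/2)\|_\infty$. It extends $v$, by uniqueness of bounded mild solutions. Cauchy's estimates give \eqref{vb}, and Vitali's theorem gives the joint continuity.

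By \eqref{vb}, the map $\xi\mapsto x+\int_0^tv(\xi(\tau),\tau)\,d\tau$ has Lipschitz constant $2\eta$ in the metric $\sup_tt^{-1/2}|\xi_1(t)-\xi_2(t)|$. Every trajectory from $x$ satisfies $|\xi(t)-x|\le2\eta\sqrt t$. This gives existence, uniqueness and continuity of $\Phi$. The last bound in \eqref{flow} is Gronwall's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Ltrack}]
The first bound in \eqref{comp} is the mean value inequality. In $\delta_hF(s)$, replacing $D(s+h)$ by $D(s)$ costs at most $\eta t^{-1}|\delta_hD(s)|$. What remains is
\[
\int_0^1\big[\na v(A(s+h)+\mu D(s),t)-\na v(A(s)+\mu D(s),t)\big]D(s)\,d\mu .
\]
The bracket is at most $\eta t^{-1}\min(2,M|h|t^{-1/2})$. This proves \eqref{comp}.

For (2), let $D=X_2-X_1$ and $m=\|f_2-f_1\|_\CF$. A priori $\|D(t)\|_\infty=O(t^{1/2})$, and
\[
\|D(t)\|_\infty\le\int_0^t\frac\eta\tau\|D(\tau)\|_\infty\,d\tau+\frac43mt^{3/4}.
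\]
Lemma \ref{Lgron} gives $\|D(t)\|_\infty\le Cmt^{3/4}$. For each fixed $h$, \eqref{comp} now yields
\[
\|\delta_hD(t)\|_\infty\le\int_0^t\frac\eta\tau\|\delta_hD(\tau)\|_\infty\,d\tau+Cm(t|h|)^{1/2}.
\]
Lemma \ref{Lgron} gives $[D(t)]_{1/2}\le Cmt^{1/2}$. Substituting both bounds into \eqref{comp} and the equation for $D$ completes the proof.
\end{proof}

\subsection{Estimates for the pulled-back flow}

\begin{proof}[Proof of Lemma \ref{Lfluid}]
Write $\theta=t-\tau$. By \eqref{Psi} and Lemma \ref{Lker},
\begin{equation}\label{kPsi}
|\na^k\CK_\theta(\Psi(y,t)-\Psi(y',\tau))|\le C(\sqrt\theta+|y-y'|)^{-3-k},\qquad k=0,1.
\end{equation}

(1) Let $F(y)$ be the $s$-integral in $S^\Psi$, and let $s_y$ minimize $|y-Y(s,\tau)|$. Then $|y-Y(s,\tau)|\ge\frac\lam2|s-s_y|$, so $|F|\le C\theta^{-1}$.

The function $\sum_k\pa_kK_{ij}(z-X(s,\tau),\theta)X_k'(s,\tau)$ is an exact $s$-derivative. We may therefore replace the second factor $X'(s,\tau)$ by $X'(s,\tau)-X'(s_y,\tau)$, both in $F$ and in its gradient. This gives
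\[
|F|\le CN\tau^{-1/2}\theta^{-3/4},\qquad|\na F|\le CN\tau^{-1/2}\theta^{-5/4}.
\]
The geometric mean of the two bounds for $|F|$ is $CN^{1/2}\tau^{-1/4}\theta^{-7/8}$, which integrates to $CN^{1/2}t^{-1/8}$. The H\"older bound follows from \eqref{int} with $a=\frac14$.

(2) Suppose $\|(U_1\otimes U_2)(\tau)\|_\infty\le b\tau^{-5/8}$. By \eqref{kPsi}, the $y'$-integral in $B^\Psi$ is at most $Cb\tau^{-5/8}\theta^{-1/2}$, and its gradient is at most $Cb\tau^{-5/8}\theta^{-1}$. Its $\dot C^{1/2}$ seminorm is thus at most $Cb\tau^{-5/8}\theta^{-3/4}$. Hence
\[
t^{1/8}\|B^\Psi(U_1,U_2)(t)\|_\infty+t^{3/8}[B^\Psi(U_1,U_2)(t)]_{1/2}\le Cb .
\]
Recall that $\|V(t)\|_\infty\le\eta t^{-1/2}$. In the norm $\sup_tt^{1/8}\|U(t)\|_\infty$, the linear part of \eqref{Ueq} therefore has norm at most $C\eta$, and the bilinear part has norm at most $CT^{3/8}$. The contraction principle gives $U$ and the bounds on $R$.

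For continuity, note that on compact subsets of $t>0$ all the time integrals are uniform limits of their truncations to $\epsilon\le\tau\le t-\epsilon$.

(3) If $\Psi$ is real, then $\Psi(\cdot,t)$ is a bi-Lipschitz homeomorphism of $\R^2$ with positive Jacobian. After a change of variables, \eqref{Ueq} says that $v+U\circ\Psi^{-1}$ solves \eqref{fluid}. This field lies in $E_T^0$, since $\|U(t)\|_\infty=O(t^{-1/8})$.

The difference $d$ of two solutions $u_1,u_2\in E^0_T$ satisfies $d=B(u_1,d)+B(d,u_2)$. It vanishes for small times by \eqref{KT}. It vanishes afterwards because $u_1$ and $u_2$ are bounded away from $t=0$ and $\|\CK_\theta\|_1\le C\theta^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lext}]
For $y\notin Y(\T,t)$, set
\[
\CE W(y,t)=\int_\T q(y,s,t)W(s,t)\,ds,\qquad q(y,s,t)=\frac{|y-Y(s,t)|^{-3}}{\int_\T|y-Y(s',t)|^{-3}\,ds'}.
\]
On the curve, define $\CE W$ to be $W$.

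Let $d$ be the distance from $y$ to the curve, attained at $s_y$. Then $|y-Y(s,t)|$ is comparable to $d+|s-s_y|$. It follows that
\[
\int_\T q\,|s-s_y|\,ds\le Cd .
\]
Indeed, for $d\le1$ the denominator of $q$ is comparable to $d^{-2}$, and for $d\ge1$ the bound is trivial. In particular $|\CE W(y,t)-W(s_y,t)|\le Cd\|W'\|_\infty$, so $\CE W$ is continuous across the curve.

Next, $|\na_yq|\le6q/d$ and $|\pa_tq|\le6q\|\pa_tY\|_\infty/d$, and both derivatives have zero integral in $s$. Subtracting $W(s_y,t)$ and using \eqref{Wb}, we obtain, off the curve,
\[
|\na\CE W|\le C\|W\|_\CW,\qquad|\pa_t\CE W|\le\|\pa_tW\|_\infty+C\|W'\|_\infty\|\pa_tY\|_\infty\le Ct^{-1/2}\|W\|_\CW .
\]
The set $\{(Y(s,t),t):t>0\}$ is a $C^1$ surface across which $\CE W$ is continuous. So these bounds hold in the sense of distributions for $t>0$. Integrating them, and using $\|\CE W(t)\|_\infty\le\|W(t)\|_\infty\to0$ as $t\to0$, gives the claim.
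\end{proof}

\subsection{Estimates for the string velocity}

\begin{proof}[Proof of Lemma \ref{Lstring}]
Fix $t$, and put $A=X(t)$ and $D_\theta=X(t-\theta)-X(t)$. Define
\[
J_\theta(D)(s)=\int_\T\CK_\theta\big(A(s)-A(s')-D(s')\big)\big((A'+D')\otimes(A'+D')\big)(s')\,ds' .
\]
Then $S_X(t)=\int_0^tJ_\theta(D_\theta)\,d\theta$. Let
\[
g_X=\int_0^\infty J_\theta(0)\,d\theta+\frac14\Lambda A,\qquad
H_X=\int_0^t\big(J_\theta(D_\theta)-J_\theta(0)\big)\,d\theta-\int_t^\infty J_\theta(0)\,d\theta .
\]
The bounds on $g_X$ follow from Lemma \ref{Lg}, since $[A']_{1/8}\le C_Nt^{-1/8}$ by interpolation.

To bound $H_X$, we first claim that
\begin{equation}\label{Db}
\|D_\theta\|_\infty\le\tfrac14\theta t^{-1/2}\le\tfrac14\sqrt\theta,\qquad\|D_\theta'\|_\infty\le C_N(\theta/t)^{1/2}.
\end{equation}
The first bound follows by integrating $\pa_tX$. The second is clear for $\theta\ge t/2$. For $\theta\le t/2$, apply \eqref{diffq} with $h=\theta$, using $\|\delta_\theta D_\theta\|_\infty\le CN\theta^{3/2}t^{-1/2}$ and $[D_\theta']_{1/2}\le CNt^{-1/2}$.

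Let $\mu\in[0,1]$, $z=A(s)-A(s')-\mu D_\theta(s')$ and $\xi=Y(s,t)-Y(s',t)$. Then $|z-\xi|\le\frac14(|\xi|+\sqrt\theta)$. By Lemma \ref{Lker},
\[
|\na^k\CK_\theta(z)|\le C(\sqrt\theta+|s-s'|)^{-3-k},\qquad k=0,1,2 .
\]
Differentiate $J_\theta(\mu D_\theta)$ in $\mu$ and use \eqref{Db}. For $k=0,1$ this gives
\[
\|\pa_s^k(J_\theta(D_\theta)-J_\theta(0))\|_\infty\le C\theta^{-1-k/2}\big(\theta^{-1/2}\|D_\theta\|_\infty+\|D_\theta'\|_\infty\big)\le C_N\theta^{-1-k/2}(\theta/t)^{1/2}.
\]
Likewise, for all $\theta>0$,
\[
\|\pa_s^kJ_\theta(0)\|_\infty\le C\theta^{-k/2}\min(\theta^{-1},\theta^{-3/2}).
\]
Interpolating between $k=0$ and $k=1$ and integrating in $\theta$, we obtain $\|H_X\|_\infty\le C_N\ln(2/t)$ and
\[
[H_X]_{1/2}\le C_N\int_0^t\theta^{-3/4}t^{-1/2}\,d\theta+C\int_t^\infty\theta^{-5/4}\,d\theta\le C_Nt^{-1/4}.\qedhere
\]
\end{proof}

\section{Construction of the Local Solution}\label{s4}

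\subsection{Setup of the fixed-point argument}
We perturb a history that almost moves with the free flow.

\begin{definition}
A string history $Y$ on $[0,T]$ with $Y(0)=X_0$ is \emph{$\e$-approximate} if it is $C^1$ for $t>0$ and
\[
\sup_{0<t\le T}t^{1/2}[Y'(t)]_{1/2}+\|\pa_tY-v\circ Y\|_\CF+\eta(T)+T^{1/8}\le\e .
\]
\end{definition}

The parameter $\zeta$ in the next proposition will be used to prove analyticity.

\begin{prop}\label{Pfix}
There are $\rho,\e_0>0$, depending only on $(\lam,M)$, with the following property. Let $Y$ be $\e$-approximate with constants $(\lam,M)$, where $\e\le\e_0$. For every real $\zeta$ with $|\zeta|<\e_0$, there is exactly one real $W^\zeta\in\CW_T$ such that $\|W^\zeta\|_\CW\le\rho$ and $X=Y+W^\zeta$ solves
\begin{equation}\label{zeq}
\pa_tX=u[X]\circ X+\zeta X'.
\end{equation}
This $X$ is a string history with constants $(\lam/2,2M)$, and $\|W^\zeta\|_\CW\le C(\e+|\zeta|)$. Moreover, $\zeta\mapsto W^\zeta$ extends to a holomorphic map from the disc $\{|\zeta|<\e_0\}$ to $\CW_T$, with $\|(W^\zeta)'(t)\|_\infty\le\lam/4$.
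\end{prop}

For $\zeta=0$, the pair $(u[X],X)$ is a mild solution.

To set up the proof, let $W\in\CW_T$ be complex-valued, with $\|W\|_\CW<\rho_1$, and let $\e\le\rho_1$. Put $X=Y+W$ and $\Psi(y,t)=y+\CE W(y,t)$, so that $X=\Psi\circ Y$. We have
\[
\pa_tX=v\circ Y+f,\qquad\|f\|_\CF\le\e+\rho_1 .
\]
By \eqref{Wb}, \eqref{vb} and Lemma \ref{Lext}, we can fix $\rho_1=\rho_1(\lam,M)$ so small that \eqref{Psi} holds and Lemmas \ref{Lfluid} and \ref{Lstring} apply with $N=M+1$. With $U$ from Lemma \ref{Lfluid}, define
\[
\CN(W)=v\circ X+U\circ Y-\pa_tY+\tfrac14\Lambda W,\qquad\CT_\zeta(W)=\CI\big[\CN(W)+\zeta X'\big].
\]
Here $\CI$ is the solution operator of $\pa_t+\frac14\Lambda$ with zero initial value. If $W$ is real, then $v\circ X+U\circ Y=u[X]\circ X$. By Lemma \ref{LI}, for real $W$ and $\zeta$, equation \eqref{zeq} is therefore equivalent to $W=\CT_\zeta(W)$.

\subsection{Bounds for the mapping}
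The function $\CN(W)$ is continuous for $t>0$. By Lemma \ref{Lstring},
\[
\CN(W)=-\tfrac14\Lambda Y-(\pa_tY-v\circ Y)+(v\circ X-v\circ Y)+g_X+H_X+R\circ Y .
\]
We estimate these terms in $\CF_T$, recalling that $\eta+T^{1/8}\le\e$.
\begin{itemize}
\item We have $\|\Lambda Y\|_\infty\le C[Y']_{1/8}\le Ct^{-1/8}$ and $[\Lambda Y]_{1/2}\le C\e t^{-1/2}$. So the first two terms have norm at most $C\e$.
\item By \eqref{comp} and \eqref{Wb}, the third term has norm at most $C\eta\|W\|_\CW\le C\e$.
\item By Lemmas \ref{Lfluid} and \ref{Lstring}, $\|H_X\|_\CF+\|R\circ Y\|_\CF\le CT^{1/8}\le C\e$.
\item Interpolation gives $[Y']_{1/4}^2\le2M\e t^{-1/2}$ and $[W']_{1/4}^2\le6\|W\|_\CW^2t^{-1/2}$. Hence $\|g_X\|_\CF\le C(\e+\|W\|_\CW^2)$.
\end{itemize}
Also $\|X'\|_\CF\le C$. By Lemma \ref{LI}, for all $\zeta\in\BC$,
\begin{equation}\label{Tb}
\|\CT_\zeta(W)\|_\CW\le C_1\big(\e+|\zeta|+\|W\|_\CW^2\big).
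\end{equation}

\subsection{Contraction and the proof of Proposition \ref{Pfix}}
We first check that $\CN$ is holomorphic on the ball $\|W\|_\CW<\rho_1$. Along a complex line in $\CW_T$, the quantities $X$, $X'$, $\Psi$ and $\na\Psi$ are affine in the parameter. Each Picard iterate for \eqref{Ueq}, evaluated at a fixed $(y,t)$, is an integral of holomorphic functions with uniform integrable bounds. It is therefore holomorphic in the parameter. So are the uniform limit $U(y,t)$ and the value $\CN(W)(s,t)$.

Since $\CN$ is bounded in $\CF_T$, Cauchy's formula shows that its Taylor coefficients along the line belong to $\CF_T$ and obey Cauchy's estimates there. Thus $\CN$ is bounded and holomorphic along complex lines as an $\CF_T$-valued map. Hence it is holomorphic, and so is $\CT_\zeta$.

Choose $\rho\le\rho_1/2$ with $C_1\rho\le1/32$. Then choose $\e_0\le\rho_1$ with $2C_1\e_0\le\rho/8$. By \eqref{Tb},
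\[
\|\CT_\zeta(W)\|_\CW\le\rho/4\qquad\text{whenever }\|W\|_\CW<2\rho,\ |\zeta|<\e_0 .
\]
By Cauchy's estimate, the differential of $\CT_\zeta$ has norm at most $\frac14$ on the closed ball of radius $\rho$. So $\CT_\zeta$ is a contraction of that ball.

Let $W^\zeta$ be the fixed point. By \eqref{Tb}, $\|W^\zeta\|_\CW\le2C_1(\e+|\zeta|)$. The iterates $\CT_\zeta^n(0)$ are holomorphic in $\zeta$, are real for real $\zeta$, and converge uniformly to $W^\zeta$. The bound $\|(W^\zeta)'\|_\infty\le\lam/4$ is part of the choice of $\rho_1$, and it implies that $Y+W^\zeta$ is $(\lam/2,2M)$-stretched for real $\zeta$. \qed

\subsection{Proof of Theorem \ref{T1}(2)}
We obtain an approximate history by mollifying $Z(t)$ at scale $t$. Let $\epsilon>\omega(Z)$ be small. Take $T$ so small that (K1) holds, $\eta(T)+T^{1/8}\le\epsilon$, and
\[
\|\delta_h^2Z(t)\|_\infty\le\epsilon t\qquad\text{for }|h|\le t\le T.
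\]
Let $\varphi$ be a smooth even probability density supported in $[-\frac12,\frac12]$. Put
\[
\varphi_t=t^{-1}\varphi(\cdot/t),\qquad\chi_t=\varphi_t*\varphi_t,\qquad Y(t)=\chi_t*Z(t),\qquad Y(0)=X_0 .
\]
For an even function $\psi$ supported in $[-t,t]$,
\[
\Big\|\psi*Z(t)-Z(t)\int\psi\Big\|_\infty=\frac12\Big\|\int\psi(h)\,\delta_h^2Z(t)\,dh\Big\|_\infty\le\epsilon t\|\psi\|_1 .
\]
Apply this to $\psi=\chi_t$, $\chi_t''$ and $\pa_t\varphi_t$, and note that $\pa_t\chi_t=2\varphi_t*\pa_t\varphi_t$. We get
\begin{equation}\label{moll}
\|Y-Z\|_\infty\le\epsilon t,\qquad\|Y''\|_\infty\le\frac{C\epsilon}t,\qquad\|\pa_s^k((\pa_t\chi_t)*Z)\|_\infty\le\frac{C\epsilon}{t^k}\quad(k=0,1).
\end{equation}
For $|h|\ge t$ we have $|\delta_hY-\delta_hZ|\le2\epsilon|h|$. For $0<|h|\le t$ we have $|h^{-1}\delta_hY-t^{-1}\delta_tY|\le C\epsilon$. By (K1), $Y(t)$ is therefore $(\lam/2,2M)$-stretched when $\epsilon$ is small. Interpolation then gives $t^{1/2}[Y']_{1/2}\le C\epsilon^{1/2}$.

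Since $\pa_tZ=v\circ Z$, the residual is
\[
f:=\pa_tY-v\circ Y=(\pa_t\chi_t)*Z+\chi_t*(v\circ Z-v\circ Y)+\big(\chi_t*(v\circ Y)-v\circ Y\big).
\]
By \eqref{vb} and \eqref{moll}, $\|v\circ Z-v\circ Y\|_\infty\le\eta\epsilon$ and $\|(v\circ Y)'\|_\infty\le2M\eta/t$. Hence $\|f\|_\infty+t\|f'\|_\infty\le C\epsilon$, and so $\|f\|_\CF\le C\epsilon$.

Thus $Y$ is $C\epsilon^{1/2}$-approximate. If $\omega_*$ is small, Proposition \ref{Pfix} gives a mild solution $X=Y+W$ with constants $(\lam/4,4M)$. Now let $\epsilon\downarrow\omega(Z)$ and shorten the time interval accordingly. By the uniqueness in Proposition \ref{Pfix}, this only restricts $W$. We conclude that $\kappa(X)\le C\omega(Z)^{1/2}$. The last inequality in (2) is arranged by decreasing $\omega_*$, once $\kappa_*$ has been fixed in Section \ref{s52}. \qed

\section{Properties of the Mild Solutions}\label{s5}

\subsection{Comparison with the passive string}
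Let $(u,X)$ be any mild solution with constants $(\lam,M)$. Apply Lemma \ref{Lfluid} on a short interval, with $Y=X$ and $\Psi=\mathrm{id}$. It gives $u=v+S[X]+R$. Moreover, the quantity
\[
m(T):=\|\pa_tX-v\circ X\|_{\CF_T}=\|(S[X]+R)\circ X\|_{\CF_T}
\]
satisfies
\begin{equation}\label{mb}
m(T)\le CN_T+C(\lam,M,N)T^{1/8},\qquad N_T:=\sup_{0<t\le T}t^{1/2}[X'(t)]_{1/2},
\end{equation}
where $N$ is any upper bound for $N_T$. In particular $\limsup_{T\to0}m(T)\le C\kappa(X)$.

\begin{proof}[Proof of Theorem \ref{T1}(1) and of \eqref{layer}]
Apply Lemma \ref{Ltrack}(2) to $X$ and $Z$ on $[0,t]$, and integrate in time. This gives
\begin{equation}\label{XZ}
\|\delta_h(X-Z)(t)\|_\infty\le Cm(t)(t|h|)^{1/2}.
\end{equation}
Fix $L\ge1$ with $Cm(t)L^{-1/2}\le\lam/4$ for all small $t$. If $|h|\ge Lt$, then
\[
\tfrac34\lam|h|\le|\delta_hZ(s,t)|\le\tfrac54M|h|.
\]
If $t\le|h|\le Lt$, use this bound at time $t/L$ and then apply \eqref{flow}. Since $L^{\eta(t)}\le\frac32$ for small $t$, we obtain (K1) with constants $(\lam/2,2M)$.

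For $|h|\le t$, \eqref{XZ} also gives
\[
\|\delta_h^2Z(t)\|_\infty\le t^{3/2}[X'(t)]_{1/2}+Cm(t)\,t .
\]
Hence $\omega(Z)\le C\kappa(X)$. Finally, \eqref{diffq} and \eqref{XZ} with $h=t$ give \eqref{layer} when $\kappa(X)=0$.
\end{proof}

\begin{lem}\label{LC1}
A mild solution with $X\in C([0,T];C^1)$ is regular.
\end{lem}

\begin{proof}
For $|h|\le\sqrt t$, uniform continuity of $X'$ gives
\[
|\delta_hX'|\le\min\big(o(1),\,N_T(|h|/t)^{1/2}\big)\le o(1)(|h|/t)^{1/4}\qquad(t\to0).
\]
For $|h|\ge\sqrt t$ we have $|\delta_hX'|\le2Mt^{1/8}(|h|/t)^{1/4}$. Thus $[X'(t)]_{1/4}=o(t^{-1/4})$.

By \eqref{vb} and \eqref{mb}, Lemma \ref{Lstring} applies with $Y=X$ for small times. It gives
\[
\pa_tX+\tfrac14\Lambda X=v\circ X+f,\qquad[f(t)]_{1/2}=o(t^{-1/2}),
\]
where $f=g_X+H_X+R\circ X$. Use Duhamel's formula on $[t/2,t]$, together with \eqref{Ihold}. We obtain
\[
[X'(t)]_{1/2}\le Ct^{-1/4}[X'(t/2)]_{1/4}+C\sup_{t/2\le\tau\le t}[f(\tau)]_{1/2}+C\int_{t/2}^t\frac{\eta(t)\,d\tau}{\tau\sqrt{t-\tau}}=o(t^{-1/2}).\qedhere
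\]
\end{proof}

\subsection{Uniqueness and continuation}\label{s52}
We first record a restarting property. Let $(u,X)$ be a mild solution on $[0,T]$, and let $0<t_0<T$. By the semigroup property, $(u,X)(t_0+\cdot)$ is a mild solution with data $(u(t_0),X(t_0))\in L^\infty\times C^{1,1/2}$. It is regular, because $[X']_{1/2}$ is bounded near $t_0$.

\begin{proof}[Proof of Theorem \ref{T1}(3)]
Let $(u_i,X_i)$, $i=1,2$, be two such solutions. Choose $\kappa_*$ small, and then $T$ small. By \eqref{mb}, $X_1$ is $\e_0$-approximate on $[0,T]$. By \eqref{mb} and Lemma \ref{Ltrack}(2), $\|X_2-X_1\|_\CW\le\rho$.

Since $u_i=u[X_i]$, both $W=0$ and $W=X_2-X_1$ solve the problem in Proposition \ref{Pfix} with $Y=X_1$ and $\zeta=0$. So the two solutions agree for a short time. By continuity, they agree at the end of any interval on which they agree. Restarting there, where both are regular, shows that they agree as long as both exist.
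\end{proof}

Parts (1)--(3) give the equivalence and the uniqueness asserted in Theorem \ref{T1}. It remains to continue the solution.

For data $(u_0,X_0)\in L^\infty\times C^{1,1/2}$, Picard iteration and \eqref{vb} give $\|v(t)\|_\infty\le C\|u_0\|_\infty$ and $[v(t)]_{1/2}\le Ct^{-1/4}\|u_0\|_\infty$ for small $t$. Hence the constant history $Y\equiv X_0$ is $O(T^{1/8})$-approximate. Proposition \ref{Pfix} gives a regular solution whose lifespan is bounded below in terms of $\lam$, $M$, $\|u_0\|_\infty$ and $[X_0']_{1/2}$.

For a solution on $[0,T]$, these quantities are uniformly controlled at all times $t_0\in[T/2,T]$. Restart at some $t_0<T$ close to $T$. By uniqueness, the new solution agrees with the old one on $[t_0,T]$, and it extends it beyond $T$. The union of all extensions is the maximal solution. This completes the proof of Theorem \ref{T1}.

\subsection{Higher-order regularity}

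\begin{proof}[Proof of Theorem \ref{T2}]
Suppose first that the solution $X$ is itself $\e$-approximate on $[0,T]$, with $\e\le c_1(\lam,M)$. Apply Proposition \ref{Pfix} with $Y=X$. For real $\zeta$ with $|\zeta|<c_1$, put
\[
X^\zeta=X+W^\zeta,\qquad\hat X(s,t)=X^\zeta(s-\zeta t,t).
\]
A shift in $s$ does not change $S[\,\cdot\,]$, so $u[\hat X]=u[X^\zeta]$. By \eqref{zeq}, $\pa_t\hat X=u[\hat X]\circ\hat X$. Thus $\hat X$ gives a mild solution with the same data as $X$.

This solution has constants $(\lam/2,2M)$, and $\kappa(\hat X)\le Cc_1$. If $c_1$ is small, Theorem \ref{T1}(3) gives $\hat X=X$. Therefore
\[
X'(s+\zeta t,t)=X'(s,t)+(W^\zeta)'(s,t).
\]
The right-hand side is holomorphic for $|\zeta|<c_1$ and is bounded by $2M$. Cauchy's estimates give \eqref{anal} on $(0,T]$, with $c=c_1$.

By \eqref{mb}, a solution with small $\kappa(X)$ is $c_1$-approximate for a short time. This proves the second assertion.

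For the first, fix $t_1\in(0,T]$ and restart at $t_0\in[t_1/2,t_1)$. On a shifted interval of length $T'$, we have $\eta(T')+N_{T'}\le C'\sqrt{T'}$, with $C'$ independent of $t_0$. By \eqref{mb}, the shifted solution is $c_1$-approximate on $[0,t_1-t_0]$ when $t_0$ is close to $t_1$. Hence $X(\cdot,t_1)$ is analytic.
\end{proof}

\begin{rmk}
Suppose $u_0\in L^p$ with $2\le p<\infty$. The $s$-integral in $S[X]$ is $O(\theta^{-1/2})$ in $L^1$ and $O(\theta^{-1})$ in $L^\infty$, so $\|S[X](t)\|_p\le Ct^{1/(2p)}$. By Lemma \ref{Lpers}, $u(t)\to u_0$ in $L^p$ as $t\to0$. For small $t_0>0$ we thus have $u(t_0)\in L^p\cap L^\infty$. By uniqueness, the solution then coincides with the one of \cite{TW} issued from time $t_0$, as long as both exist.
\end{rmk}

\section{Sufficient Conditions and Solutions with $u_0\in L^2(\R^2)$}\label{s6}

\subsection{The strain between the two time scales}
By \eqref{vb} and Taylor's formula, a chord $d(t)=\delta_hZ(s,t)$ satisfies
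\begin{equation}\label{chord}
|\dot d(t)-\na v(Z(s,t),t)\,d(t)|\le\eta(t)\,t^{-3/2}|d(t)|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\ell>0$ be small, $|h|\le\ell$, and $\eta=\eta(\ell)\le\frac18$. By \eqref{flow},
\[
|d(t)-\delta_hX_0(s)|\le4\eta\ell\quad(t\le\ell^2),\qquad|d(t)|\le(M+1)\,\ell\,(t/\ell^2)^{1/8}\quad(\ell^2\le t\le\ell).
\]
So the integral of the right-hand side of \eqref{chord} over $[\ell^2,\ell]$ is at most $4\eta(M+1)^2\ell$.

Let $P(s,t)$ solve $\pa_tP=\na v(Z(s,t),t)P$ for $t\ge\ell^2$, with $P=I$ for $t\le\ell^2$. Between any two times in $[\ell^2,\ell]$, the propagator of this equation has norm at most $e^{\CA+o(1)}$. Duhamel's formula gives
\begin{equation}\label{lin}
\delta_hZ(s,t)=P(s,t)\,\delta_hX_0(s)+o(\ell)\qquad(\ell\to0),
\end{equation}
uniformly in $s\in\T$, $|h|\le\ell$ and $t\le\ell$. The matrix $P$ does not depend on $h$, and $|P^{\pm1}|\le e^{\CA+o(1)}$.

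Take $|h|=\ell$ in \eqref{lin}. This gives the inequalities in (K1), with constants $(\frac12e^{-\CA}\lam,\,2e^{\CA}M)$, for $|h|$ below some $\ell_0$. For $|h|\ge\ell_0$ and small $t$, they follow from $|Z-X_0|\le2\eta\sqrt t$.

Next take $t=\ell$ and add \eqref{lin} for $h$ and $-h$. This gives $\omega(Z)\le e^\CA\omega(X_0)$. Part (1) now follows from Theorem \ref{T1}.

If $\CA=0$, then $P\to I$ uniformly. For $X_0\in C^1$, \eqref{lin} then gives $t^{-1}\delta_tZ(t)\to X_0'$ uniformly. Part (2) follows from \eqref{layer}.

Finally, suppose $\|e^{t\Delta}u_0\|_\infty=O(t^{-\sigma})$ with $0\le\sigma<\frac12$. By Lemma \ref{Lpers} and \eqref{vb}, $\|\na v(t)\|_\infty=O(t^{-1/2-\sigma})$. This is integrable, so $\CA=0$.
\end{proof}

\subsection{Reduction to the heat flow}
For $L^2$ data, the nonlinearity and the motion of the particles change the strain only by an integrable amount. The underlying fact, that the Duhamel term has better summability than the heat flow, is familiar; see \cite{CP}.

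\begin{lem}\label{Lheat}
If $u_0\in L^2$ and $T$ is small, then
\[
\int_0^T\sup_{x\in\R^2}\big|\na v(\Phi_t(x),t)-\na e^{t\Delta}u_0(x)\big|\,dt<\infty .
\]
\end{lem}

\begin{proof}
By the embedding $\dot H^{1/2}\subset L^4$ and Plancherel's theorem,
\[
\int_0^\infty t^{-1/2}\|e^{t\Delta}u_0\|_4^2\,dt\le C\|u_0\|_2^2 .
\]
By Lemma \ref{Lpers}, $\int_0^Tt^{-1/2}\|v(t)\|_4^2\,dt<\infty$ as well.

Restart the equation for $v$ at time $t/2$. The finite quantity $\mu=\sup_{t/2<\tau\le t}(\tau-t/2)^{1/4}\|v(\tau)\|_\infty$ satisfies $\mu\le C\|v(t/2)\|_4+C\eta\mu$. Hence $\|v(t)\|_\infty\le Ct^{-1/4}\|v(t/2)\|_4$. Together with \eqref{vb}, this shows that
\[
\beta(t):=\|v(t)\|_\infty+\sqrt t\,\|\na v(t)\|_\infty\in L^2(0,T).
\]

Split the time integral in $B(v,v)$ at $t/2$. We use $\|\na\CK_\theta\|_2\le C\theta^{-3/2}$ on the first part and $\|\CK_\theta\|_1\le C\theta^{-1/2}$ on the second:
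\[
\|\na B(v,v)(t)\|_\infty\le Ct^{-3/2}\int_0^{t/2}\|v(\tau)\|_4^2\,d\tau+C\int_{t/2}^t\frac{\beta(\tau)^2\,d\tau}{\sqrt{\tau(t-\tau)}} .
\]
By Fubini's theorem, the right-hand side is integrable on $(0,T)$.

It remains to bound
\[
|\na e^{t\Delta}u_0(\Phi_t(x))-\na e^{t\Delta}u_0(x)|\le\big(t\|\na^2e^{t\Delta}u_0\|_\infty\big)\cdot\frac1t\int_0^t\beta(\tau)\,d\tau .
\]
The first factor is at most $Ct^{-1/4}\|e^{t\Delta/2}u_0\|_4$, so it lies in $L^2(0,T)$. The second lies in $L^2(0,T)$ by Hardy's inequality. Their product is integrable.
\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem \ref{T4}(1)]
The formula for $\CA$ follows from Lemma \ref{Lheat}. By the Hardy-Littlewood rearrangement inequality,
\[
\|\na e^{t\Delta}u_0\|_\infty\le Ct^{-3/2}\int_0^\infty e^{-r/(Ct)}u_0^*(r)\,dr\le Ct^{-3/2}\int_0^tu_0^*(r)\,dr .
\]
The integral of the right-hand side over $t>0$ is $C\int_0^\infty r^{-1/2}u_0^*(r)\,dr$. This is finite for $u_0\in L^{2,1}$, and then $\CA=0$.

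If $u_0^*(r)=O(r^{-1/2}/\ln(1/r))$, the right-hand side is $O(1/(t\ln(1/t)))$. Since $\int_{h^2}^h\frac{dt}{t\ln(1/t)}=\ln2$, we get $\CA<\infty$. In all cases, Theorems \ref{T1} and \ref{T3} and Lemma \ref{LC1} give the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(2)]
Define
\[
F(t,a)=\sup_{s\in\T}|\na e^{t\Delta}u_0(X_0(s)+a)|,\qquad\mathcal S=\Big\{a\in\R^2:\int_0^1F(t,a)\,dt=\infty\Big\}.
\]
The set $\mathcal S$ is Borel. For $a\notin\mathcal S$, the data $(u_0,X_0+a)$ have $\CA=0$ by (1), so Theorem \ref{T3} applies.

Suppose $\dim\mathcal S>1$. By Frostman's lemma \cite[Theorem 8.8]{Ma}, there are $d\in(1,2)$ and a nonzero finite measure $\mu$ supported in $\mathcal S$ that gives mass at most $r^d$ to every disc of radius $r$.

Let $p_t(x)=\sqrt t\,(\sqrt t+|x|)^{-3}$. Summing over dyadic annuli gives $\|p_t*\mu\|_\infty\le Ct^{(d-2)/2}$. Since $|\na\Gamma_t|\le Ct^{-1/2}p_t$, the Cauchy-Schwarz inequality gives
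\[
|\na e^{t\Delta}u_0|^2\le Ct^{-1}\,p_t*|u_0|^2 .
\]
Cover $X_0(\T)$ by at most $Ct^{-1/2}$ discs of radius $\sqrt t$, with centers $x_k$. A shift of size $\sqrt t$ changes $p_t$ by a bounded factor. Therefore
\[
\int F(t,a)^2\,d\mu(a)\le\frac Ct\sum_k\int(p_t*|u_0|^2)(x_k+a)\,d\mu(a)\le Ct^{(d-5)/2}\|u_0\|_2^2 .
\]
Since $d>1$, it follows that $\int_0^1\|F(t,\cdot)\|_{L^2(\mu)}\,dt<\infty$. Hence $\mu(\mathcal S)=0$, which is a contradiction.
\end{proof}

\subsection{Non-existence}

\begin{proof}[Proof of Theorem \ref{T4}(3)]
Let $\phi\ge0$ be smooth on $(0,\infty)$, zero for $r\ge1$, and equal to $\ln\ln(1/r)/\ln(1/r)$ for small $r$. Define
\[
\psi(x)=-\frac{x_1x_2}{|x|^2}\,\phi(|x|),\qquad u_\star=(-\pa_2\psi,\pa_1\psi).
\]
The pointwise bound on $u_\star$ is immediate. It implies $u_\star\in L^{2,q}$ for every $q>1$, because $\int^\infty(\ln y/y)^q\,dy<\infty$.

Since $\psi$ is odd in each variable,
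\[
\na e^{t\Delta}u_\star(0)=\alpha(t)\Sigma,\qquad\Sigma=\operatorname{diag}(1,-1),\qquad\alpha(t)=\int_{\R^2}\frac{x_1^2x_2^2}{4t^2|x|^2}\,\Gamma_t(x)\phi(|x|)\,dx .
\]
Restricting the integral to $\sqrt t\le|x|\le2\sqrt t$ shows that $\alpha(t)\ge c\ln\ln(1/t)/(t\ln(1/t))$ for small $t$. Hence
\begin{equation}\label{div}
\int_{h^2}^h\alpha(t)\,dt\ge c\ln\ln(1/h)\to\infty\qquad(h\to0).
\end{equation}
For $u_0=\tilde u+b\,u_\star(\cdot-X_0(s_0))$, Lemma \ref{Lheat} and the proof of (1) give
\[
\na v(Z(s_0,t),t)=b\alpha(t)\Sigma+e(t),\qquad e\in L^1(0,T).
\]

Suppose that a mild solution exists. By Theorem \ref{T1}(1), (K1) holds with some constants $(\lam,M)$. For small $h>0$, the vector $\xi(t)=h^{-1}\delta_hZ(s_0,t)$ then satisfies $\lam\le|\xi(t)|\le M$ on $[h^2,h]$. By \eqref{chord},
\begin{equation}\label{err}
\int_{h^2}^h|\dot\xi-b\alpha\Sigma\xi|\,dt\le M\int_0^h|e|\,dt+2M^2\eta(h)\to0\qquad(h\to0).
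\end{equation}
Fix $L>0$ with $\sqrt2Me^{-L}<\lam$. By \eqref{div}, for small $h$ there are times $h^2\le t_-<t_0<t_+\le h$ with
\[
\int_{t_-}^{t_0}b\alpha\,dt=\int_{t_0}^{t_+}b\alpha\,dt=L .
\]
By \eqref{err}, $\xi(t_\pm)=e^{\pm L\Sigma}\xi(t_0)+o(1)$. The first component at $t_+$ and the second component at $t_-$ give
\[
e^L|\xi_1(t_0)|\le M+o(1),\qquad e^L|\xi_2(t_0)|\le M+o(1).
\]
So $|\xi(t_0)|<\lam$ for small $h$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}(4)]
Every divergence-free $L^2$ field has an open neighborhood $\mathcal O$ on which $\|e^{t\Delta}u_0\|_{E_T}$ is uniformly small for some $T>0$. By \eqref{KT}, the map $u_0\mapsto v\in E_T$ is Lipschitz on $\mathcal O$. By Lemma \ref{Lgron}, two flow maps satisfy
\[
|\Phi_t(x)-\tilde\Phi_t(x)|\le4\sqrt t\,\|v-\tilde v\|_{E_T}.
\]
So $Z$ depends continuously on $u_0\in\mathcal O$.

Let $\mathcal O_n$ be the set of $u_0\in\mathcal O$ such that $|h|/n\le|\delta_hZ(s,t)|\le n|h|$ whenever $t\le|h|\le\min(T,1/n)$. This set is closed in $\mathcal O$. The proof of (3) used (K1) only for small $h$, so $\mathcal O_n$ contains none of the flows in (3). Those flows are dense, as one sees by taking $\tilde u\in C_c^\infty$ and $b$ small. Thus $\mathcal O_n$ is nowhere dense.

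By Theorem \ref{T1}(1), every $u_0\in\mathcal O$ that admits a mild solution lies in some $\mathcal O_n$. Countably many sets $\mathcal O$ cover the space, and the claim follows.
\end{proof}

\begin{rmk}\label{R4}
Parts (3) and (4) remain true if the requirement $u\in E_T^0$ is replaced by $u\in L^4(\R^2\times(0,T))$. This space contains the energy class $L^\infty_tL^2_x\cap L^2_tH^1_x$.

Indeed, for $u_0\in L^2$ and any string history $X$, both $e^{t\Delta}u_0$ and $S[X]$ lie in $L^4_{x,t}$. By Lemma \ref{Lpers}, so does $u[X]$ on a short interval. Since $\|\CK_\theta\|_{4/3}\le C\theta^{-3/4}$, the Hardy-Littlewood-Sobolev inequality in time shows that $B$ is bounded on $L^4_{x,t}$. Hence every $L^4_{x,t}$ solution of \eqref{fluid} equals $u[X]\in E_T^0$ for a short time.
\end{rmk}

\appendix

\section{Parabolic Estimates and Calculus Results}

\begin{lem}\label{Lker}
The kernel $K(\cdot,\theta)$ extends to an entire function on $\BC^2$, and for $k\ge0$
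\[
|\na^kK(z,\theta)|\le C_k(\sqrt\theta+|z|)^{-2-k}\qquad\text{if }|\operatorname{Im}z|\le\sqrt\theta+\tfrac12|\operatorname{Re}z| .
\]
In particular, if $\xi\in\R^2$ and $|z-\xi|\le\frac14(\sqrt\theta+|\xi|)$, then $|\na^k\CK_\theta(z)|\le C_k(\sqrt\theta+|\xi|)^{-3-k}$.
\end{lem}

\begin{proof}
Write $z=x+iy$. In the stated region, $\operatorname{Re}(z\cdot z)=|x|^2-|y|^2\ge\frac12|x|^2-2\theta$. Hence, for all $\theta'\ge\theta$,
\[
|\na^k\Gamma_{\theta'}(z)|\le C_k\,\theta'^{\,-1-k/2}e^{-|x|^2/(16\theta')}.
\]
Insert this into \eqref{Kdef}, and use $|z|\le C(\sqrt\theta+|x|)$.

For the last claim, note that $|y|\le\frac14(\sqrt\theta+|\xi|)$ and $|x|\ge\frac34|\xi|-\frac14\sqrt\theta$. So $z$ lies in the region, and $\sqrt\theta+|z|\ge\frac34(\sqrt\theta+|\xi|)$.
\end{proof}

For $a>0$ and $r>0$, we have the elementary inequality
\begin{equation}\label{int}
\int_0^t\min(\theta^{a-1},\,r\theta^{-a-1})\,(t-\theta)^{-1/2}\,d\theta\le C_a\,r^{1/2}t^{-1/2}.
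\end{equation}
For $\theta\le t/2$, use that the minimum has integral $C_ar^{1/2}$ over $(0,\infty)$. For $\theta\ge t/2$, bound it by $r^{1/2}\theta^{-1}$.

\begin{lem}\label{LI}
For $f\in\CF_T$, the function $\CI f(t)=\int_0^te^{-(t-\tau)\Lambda/4}f(\tau)\,d\tau$ is the unique $W\in\CW_T$ with $\pa_tW+\frac14\Lambda W=f$. It satisfies $\|W\|_\CW\le C\|f\|_\CF$ and
\begin{equation}\label{Ihold}
\|W'(t)\|_\infty+t^{1/2}[W'(t)]_{1/2}\le C\sup_{0<\tau\le t}\tau^{1/2}[f(\tau)]_{1/2},
\end{equation}
with $C$ universal.
\end{lem}

\begin{proof}
The Poisson semigroup satisfies $\|\pa_s^ke^{-\theta\Lambda/4}f\|_\infty\le C\theta^{1/2-k}[f]_{1/2}$ for $k=1,2$. Integration in time, together with \eqref{int} for $a=\frac12$, gives \eqref{Ihold}. Consequently
\[
\|\Lambda W\|_\infty\le C[W']_{1/4}\le Ct^{-1/4}\|f\|_\CF,\qquad[\Lambda W]_{1/2}\le C[W']_{1/2}\le Ct^{-1/2}\|f\|_\CF .
\]
By interpolation, $W'$ and $\Lambda W$ are continuous for $t>0$. The equation holds for each Fourier mode, hence pointwise, and it gives the bound on $\pa_tW$. Uniqueness also follows mode by mode.
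\end{proof}

\begin{lem}\label{Lgron}
Let $0\le y(t)=O(t^{1/2})$ and $a\ge\frac12$. If $y(t)\le\int_0^t\frac{y(\tau)}{4\tau}\,d\tau+bt^a$ on $(0,T]$, then $y(t)\le2bt^a$.
\end{lem}

\begin{proof}
The integral operator multiplies $t^{a'}$ by $1/(4a')\le\frac12$ whenever $a'\ge\frac12$. Iterate the inequality.
\end{proof}

\begin{lem}\label{Lpers}
Let $\|\cdot\|$ be one of the norms
\[
\sup_t\|f(t)\|_p\ \ (1\le p\le\infty),\qquad\sup_tt^\sigma\|f(t)\|_\infty\ \ (0\le\sigma<\tfrac12),\qquad\big\|t^{1/4}\|f(t)\|_4\big\|_{L^q(dt/t)}\ \ (q=2,4)
\]
on $(0,T]$. Suppose $u=f+B(u,u)$ and $\|u\|_{E_T}$ is small, depending on the norm. Then $\|u\|\le2\|f\|$ and $\|u-f\|\le C\|u\|_{E_T}\|f\|$.
\end{lem}

\begin{proof}
Since $\|\CK_\theta\|_1\le C\theta^{-1/2}$,
\[
\|B(u,f)(t)\|_p\le C\|u\|_{E_T}\int_0^t\frac{\|f(\tau)\|_p}{\sqrt{\tau(t-\tau)}}\,d\tau .
\]
So $B(u,\cdot)$ has operator norm at most $C\|u\|_{E_T}$ in each of these norms. For the last one, use Young's inequality on $((0,\infty),dt/t)$ with the kernel $y^{1/4}(1-y)^{-1/2}\mathbf 1_{y<1}$, where $y=\tau/t$. By \eqref{KT}, $u=\sum_{n\ge0}B(u,\cdot)^nf$ in $E_T$, and the claim follows.
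\end{proof}

\section{The Estimates for $g_X$}

For real curves, the next lemma is essentially a case of \cite[Lemma 3.10]{TW}.

\begin{lem}\label{Lg}
Let $Y$ be $(\lam,M)$-stretched, and let $A\in C^{1,1/2}(\T;\BC^2)$ satisfy $\|A'-Y'\|_\infty\le\lam/4$. Define
\[
g(s)=\int_0^\infty\!\!\int_\T\CK_\theta(A(s)-A(s'))(A'\otimes A')(s')\,ds'\,d\theta+\frac14\Lambda A(s).
\]
Then $\|g\|_\infty\le C(1+[A']_{1/8})$ and $[g]_{1/2}\le C(1+[A']_{1/4}^2)$.
\end{lem}

\begin{proof}
The Stokeslet
\[
G(z)=\frac1{4\pi}\Big(-\frac12\ln(z\cdot z)\,I+\frac{z\otimes z}{z\cdot z}\Big)
\]
is holomorphic in the cone $|\operatorname{Im}z|<\frac12|\operatorname{Re}z|$. We have $\int_0^\infty\na K(z,\theta)\,d\theta=\na G(z)$ for real $z\ne0$, and hence throughout the cone by Lemma \ref{Lker}. For real $h\ne0$,
\[
G(hz)=G(z)-\frac{\ln|h|}{4\pi}I,\qquad\na G(hz)=\frac{\na G(z)}h,\qquad z\cdot\na G(z)=-\frac I{4\pi}.
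\]

As in the proof of Lemma \ref{Lfluid}, we may replace the second factor $A'(s')$ by $A'(s')-A'(s)$. Fubini's theorem then applies. Using also $\Lambda A(s)=\frac1{2\pi}\int_\T\cot\frac{s-s'}2\,(A'(s')-A'(s))\,ds'$, we obtain
\begin{gather*}
g(s)=\int_\T Q(s,s')\big(A'(s')-A'(s)\big)\,ds',\\
Q(s,s')=-\pa_{s'}\big[G(A(s)-A(s'))\big]+\frac1{8\pi}\cot\frac{s-s'}2\,I .
\end{gather*}

Put $h=s-s'\in[-\pi,\pi]$ and $L=(A(s)-A(s'))/h$. The vector $L$ stays in a compact subset of the cone that depends only on $(\lam,M)$. The identities for $G$ give
\[
Q=\frac1h\,(A'(s')-L)\cdot\na G(L)+\frac1{4\pi}\Big(\frac12\cot\frac h2-\frac1h\Big)I,\qquad\pa_sL=\frac{A'(s)-L}h .
\]
Therefore, with $n_\gamma=1+[A']_\gamma$ and $0<\gamma\le\frac12$,
\begin{equation}\label{Qb}
|Q|\le Cn_\gamma|h|^{\gamma-1},\qquad|\pa_sQ|\le Cn_\gamma|h|^{\gamma-2}.
\end{equation}
Taking $\gamma=\frac18$ gives the bound on $\|g\|_\infty$.

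Next, $\int_\T Q(s,s')\,ds'=0$. Indeed, the cotangent has principal value zero. The integral of the other term over $|h|>\epsilon$ equals $G(L|_{h=-\epsilon})-G(L|_{h=\epsilon})$, which tends to $0$. Consequently
\[
g(s_1)-g(s_2)=\int_\T\big(Q(s_1,s')-Q(s_2,s')\big)\big(A'(s')-A'(s_1)\big)\,ds' .
\]
Let $r=|s_1-s_2|$, and use \eqref{Qb} with $\gamma=\frac14$. The region $|s'-s_1|\le2r$ contributes at most $Cn_{1/4}^2r^{1/2}$, by the first bound. The remaining region contributes at most
\[
Cn_{1/4}^2\,r\int_{2r}^\infty h^{-3/2}\,dh\le Cn_{1/4}^2r^{1/2},
\]
by the second. This proves the H\"older estimate.
\end{proof}

\end{document}
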